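\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
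\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\lct}{lct}

\begin{document}

\title[Existence of quasi-regular BHE 3-folds]{Quasi-regular Bismut--Hermitian--Einstein 3-folds:\\ a necessary and sufficient condition for existence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compact quasi-regular non-K\"ahler Bismut--Hermitian--Einstein (BHE) $3$-fold is a torus bundle over a K\"ahler orbifold surface whose metric has positive scalar curvature and solves a 6th order PDE. We prove that such a metric exists in a given K\"ahler class if and only if the class contains a metric of positive scalar curvature and the Mabuchi functional of the PDE is coercive modulo automorphisms. This is the analogue of the theorem of Chen--Cheng on constant scalar curvature K\"ahler metrics. In every dimension, we show that a solution of the PDE is unique up to automorphisms and is a global minimum of the Mabuchi functional, which answers a question of Apostolov--Lahdili--Lee. As an application, every smooth del Pezzo surface of degree at most $4$, as well as the general rational elliptic surface, is the base of a regular BHE $3$-fold.
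\end{abstract}

\maketitle

\section{Introduction}

A Hermitian metric is \emph{Bismut--Hermitian--Einstein} (BHE) if its fundamental form is $\partial\db$-closed and the Ricci form of its Bismut connection vanishes. These metrics are stationary for the pluriclosed flow \cite{ST}, and the K\"ahler ones are exactly the Ricci-flat K\"ahler metrics. The basic problem is to find what replaces Yau's existence theorem \cite{Yau} in the non-K\"ahler case. In complex dimension $2$ the only compact non-K\"ahler examples are Hopf surfaces \cite{GI}, so the problem begins in dimension $3$.

By \cite{ABLS}, a compact non-K\"ahler BHE $3$-fold $N$ carries a canonical pair of commuting Killing fields and a transversal K\"ahler structure. It is called \emph{quasi-regular} if these fields generate a $2$-torus, and \emph{regular} if this torus acts freely. The quotient is then a K\"ahler orbifold surface, which solves a special case of the following problem, formulated by Apostolov--Lahdili--Lee \cite{ALL}. Let $M$ be a compact connected K\"ahler manifold or orbifold of dimension $n\ge2$, let $\alpha$ be a K\"ahler class, and let $\beta\in H^{1,1}(M,\R)$ satisfy $\beta\cdot\alpha^{n-1}=0$. One looks for a K\"ahler metric in $2\pi\alpha$ such that
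\begin{equation}\label{PDE}
\Delta R+\frac{R^2}{2}-\|{\rm Rc}\|^2-\|\theta\|^2=c_{\alpha,\beta},\qquad R>0 .
\end{equation}
Here $R$ is the scalar curvature, $\theta$ is the harmonic representative of $2\pi\beta$, and $c_{\alpha,\beta}=2n(n-1)(c_1^2+\beta^2)\cdot\alpha^{n-2}/\alpha^n$, with $c_1=c_1(M)$. Quasi-regular BHE $3$-folds correspond to $n=2$ and $c_1^2+\beta^2=0$. Conversely, in this case a solution gives a BHE metric on any smooth principal $2$-torus orbibundle over $M$ whose Chern classes have the same real span as $c_1$ and $\beta$; see \cite[Thm.~1.1]{ABLS} and \cite[Sec.~2]{ALL}. For $n\geq 3$ and $\beta=0$, the equation occurs in supergravity \cite{GK} and in the theory of $Z$-critical metrics \cite{Dervan}.

The non-K\"ahler BHE $3$-folds in the literature come from symmetry or from perturbation. Apart from the locally homogeneous ones, there are the orthotoric examples of \cite{ALL} and the cohomogeneity one examples of \cite{PR}. Apostolov--Lahdili--Lee--Rochon \cite{ALLR} obtained regular examples by gluing, over special rational surfaces with $c_1^2=0,2,4$ and in classes near the boundary of the K\"ahler cone. Our first result is a general existence theorem.

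It was shown in \cite{ALL} that \eqref{PDE} is the Euler--Lagrange equation of a \emph{Mabuchi functional} $\cE$ on the space $\cH$ of K\"ahler potentials. Let $\T$ be a maximal compact torus in the reduced automorphism group $\Aut_r(M)$, and let $\cJ$ be the Aubin type functional \eqref{J}. We call $\cE$ \emph{coercive} if there are $\eps,C>0$ such that
\[
\cE(\varphi)\ge\eps\inf_{\sigma\in\T^\C}\cJ(\sigma\cdot\varphi)-C\qquad\text{for all $\T$-invariant }\varphi\in\cH .
\]
This does not depend on the choice of $\T$ or of the reference metric.

\begin{thm}\label{thm:main}
Let $M$ be a compact K\"ahler orbifold surface, and assume $\alpha\cdot\beta=0$ and $c_1^2+\beta^2\ge0$. Then \eqref{PDE} has a solution in $2\pi\alpha$ if and only if this class contains a K\"ahler metric of positive scalar curvature and $\cE$ is coercive.
\end{thm}

For constant scalar curvature K\"ahler (cscK) metrics, the corresponding equivalence is due to Chen--Cheng \cite{CC} and Berman--Darvas--Lu \cite{BDL}. The first condition in Theorem~\ref{thm:main} holds automatically when $c_1>0$, by Yau's theorem; see \cite{Sha} for a variational study of it. The necessity of the second condition is part of our next result, which holds in all dimensions.

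\begin{thm}\label{thm:nec}
Let $n\ge2$, and suppose that \eqref{PDE} has a solution in $2\pi\alpha$. Then:
\begin{enumerate}
\item[(a)] the solution minimizes $\cE$ on the whole of $\cH$;
\item[(b)] it is unique up to the action of $\Aut_r(M)$;
\item[(c)] $\cE$ is coercive.
\end{enumerate}
\end{thm}

Part (a) implies that the asymptotic slope of $\cE$ along a test configuration is non-negative. This was posed as a problem in \cite[Sec.~1 and App.~A]{ALL}, and was known for K\"ahler--Einstein Fano manifolds with $\beta=0$ by \cite{SW}. Part (b) was proved in \cite{ALL} for two solutions joined by a smooth geodesic of metrics of positive scalar curvature.

Coercivity can be verified by algebraic means, see Proposition~\ref{p:criterion}. This produces solutions on surfaces without holomorphic vector fields, with no perturbation argument.

\begin{thm}\label{thm:examples}
{\rm (a)} Let $M$ be any smooth del Pezzo surface of degree $d\le4$, and $\alpha=c_1$. Then \eqref{PDE} is solvable for all $\beta$ in a non-empty open subset of the sphere $\{\beta\cdot c_1=0,\ \beta^2=-d\}$, and for all $\beta$ in this sphere if $d=1$. Consequently, $M$ is the base of regular non-K\"ahler BHE structures on $(8-d)(S^2\times S^4)\,\sharp\,(9-d)(S^3\times S^3)$.

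{\rm (b)} Let $M$ be the blow-up of $\PP^2$ at the nine distinct base points of a pencil of cubics, all of whose members are reduced and irreducible. Then $M$ is the base of regular non-K\"ahler BHE structures on $S^1\times 9(S^2\times S^3)$.
\end{thm}

These manifolds are five of the entries in Streets' list \cite{Streets} of the possible topologies of regular BHE $3$-folds. The values $c_1^2=1,3$ do not occur for the bases constructed in \cite{ALLR}.

\medskip
The proofs rest on three observations.

First, $\cE$ need not be convex along geodesics on which the scalar curvature changes sign. We treat the potential of the Ricci form as an independent variable, and extend it harmonically along an $\eps$-geodesic. Convexity then follows from the Hodge--Riemann inequality, and the sign of $R$ matters only at one endpoint. The use of $\eps$-geodesics follows \cite{Chen,CLP}. To deduce uniqueness and coercivity, we adapt arguments of \cite{BB,DR,BDL}.

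Second, there is a continuity path, obtained by adding suitable multiples of the K-energy and of Aubin's functional to $\cE$, along which a lower bound for the scalar curvature is preserved.

Third, in dimension $2$ the equations of this path imply that a certain Hermitian metric on $\Lambda^{0,0}\oplus\Lambda^{1,0}\oplus\Lambda^{2,0}$ is Hermite--Einstein, up to a twist and controlled errors. The model for this is the Hermite--Einstein interpretation of BHE metrics by Garcia-Fernandez--Jordan--Streets \cite{GJS}, and the estimates for the pluriclosed flow in \cite{StBI,GJS}. It yields a subsolution that dominates both the volume form and the scalar curvature, and we bound it by the auxiliary Monge--Amp\`ere method of \cite{CC}.

We do not treat existence for $n\ge3$ or irregular BHE $3$-folds, and we do not prove that coercivity follows from a condition on test configurations.

\section{The Mabuchi functional}

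\subsection{Notation and background}
On an orbifold, smoothness refers to uniformizing charts. The classical results that we quote (linear elliptic theory, Yau's theorem, Chen's $\eps$-geodesics, exponential integrability of quasi-plurisubharmonic functions) rest on local estimates, integration by parts and the maximum principle, and hold on orbifolds with the same proofs.

Fix a $\T$-invariant K\"ahler metric $\omega_0\in2\pi\alpha$. For $\varphi\in\cH$ we write
\[
\omega=\omega_0+\ddb\varphi,\quad \omega^{[k]}=\frac{\omega^k}{k!},\quad V=\int_M\omega^{[n]},\quad \Box=\tr_\omega\ddb,\quad F=\log\frac{\omega^n}{\omega_0^n}.
\]
We add a subscript $\varphi$ when needed, and a subscript $0$ refers to $\omega_0$. The Ricci form is $\rho=\rho_0-\ddb F$, and $s=\tr_\omega\rho=R/2$. We write $\theta=\theta_0+\ddb b$ and $\|\partial f\|^2=\int i\partial f\wedge\db\bar f\wedge\omega^{[n-1]}$. We identify $(1,1)$-forms with endomorphisms of $\Lambda^{1,0}$, so that $|\rho|^2$ is the sum of the squares of the eigenvalues of $\rho$. Then \eqref{PDE} reads $\cS=\bar\cS$, $s>0$, where
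\[
\cS=-2\Box s+s^2-|\rho|^2-|\theta|^2 .
\]
Here $\bar\cS=c_{\alpha,\beta}/2$, $\bar s$ and $p_\beta$ denote the mean values of $\cS$, $s$ and $|\theta|^2$. They are independent of $\varphi$.

Let $\mathfrak m$ be the space of $\omega_0$-Hamiltonians of the elements of ${\rm Lie}(\T)$, constants included. For $m\in\mathfrak m$ and $\varphi\in\cH^\T$, let $m_\varphi$ be the $\omega_\varphi$-Hamiltonian of the same vector field with the same mean. Its range, and the products $\int m_\varphi m'_\varphi\,\omega^{[n]}$, do not depend on $\varphi$. Let $\mu$ be a smooth positive volume form of mass $V$.

We say that a functional has \emph{gradient} $g$ at $\varphi$ if its differential is $\int\dot\varphi\,g\,\omega^{[n]}$. We use the following functionals, normalized to vanish at $0$; the last one is defined on $\cH^\T$.
\[
\begin{array}{c|cccccc}
\text{functional}&\cE&\cK&\cP_\beta&\cJ_\mu&\cI&\cI_m\\ \hline
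\text{gradient}&\bar\cS-\cS&\bar s-s&|\theta|^2-p_\beta&\mu/\omega^{[n]}-1&1&m_\varphi
\end{array}
\]
Thus $\cK$ is the K-energy, $\cJ_\mu(\varphi)=\int\varphi\,\mu-\cI(\varphi)$, and $\cE$ is twice the functional of \cite{ALL}. We also put
\begin{equation}\label{J}
\cJ(\varphi)=V\sup\varphi-\cI(\varphi),\qquad \Ent(\varphi)=\int F\,\omega^{[n]}\geq0 .
\end{equation}
Aubin's functionals are $J=\cJ_{\omega_0^{[n]}}$ and $I=\int\varphi\,(\omega_0^{[n]}-\omega^{[n]})$. It is standard that
\begin{equation}\label{standard}
0\le\cJ-\cJ_\mu\le C_\mu,\qquad 0\le \tfrac1nJ\le I-J\le nJ,\qquad |\cK-\Ent|\le C\cJ .
\end{equation}

We need three facts from \cite[Props.~4.1, 5.4 and 6.1]{ALL}.
\begin{enumerate}
\item[(F1)] Every solution of \eqref{PDE} is moved by some element of $\Aut_r(M)$ to a $\T$-invariant one.
\item[(F2)] $\cE$ is affine along the orbits of one-parameter subgroups of $\T^\C$. Hence it is $\T^\C$-invariant if it is bounded below on $\cH^\T$.
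\item[(F3)] The linearization of $\cS$ is $2\Box^3$ plus an operator of lower order. Let $\mathcal D=\db\nabla^{1,0}$. Along a path with $\ddot\varphi=|\partial\dot\varphi|^2$ at $t=0$, the derivative $\cE''(0)$ is the sum of $2\int s|\mathcal D\dot\varphi|^2\omega^{[n]}$ and a non-negative quadratic form in $\mathcal D\dot\varphi$.
\end{enumerate}
Along such a path one also has $\cK''(0)=\int|\mathcal D\dot\varphi|^2\omega^{[n]}$ and $\cJ_\mu''(0)=\int|\partial\dot\varphi|^2\mu$.

\subsection{Freeing the Ricci potential}
For a closed real $(1,1)$-form $\eta$ and a real function $f$, put $\eta_f=\eta+\ddb f$ and
\begin{align*}
\cQ_\eta(\varphi,f)&=-\int f\,(\eta+\eta_f)\wedge\omega^{[n-1]}-\frac1{(n-1)!}\sum_{j=0}^{n-2}\int\varphi\,\eta^2\wedge\omega^j\wedge\omega_0^{n-2-j},\\
\cL_\eta(\varphi,f)&=-\int f\,\omega^{[n]}-\frac1{n!}\sum_{j=0}^{n-1}\int\varphi\,\eta\wedge\omega^j\wedge\omega_0^{n-1-j}.
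\end{align*}
Integration by parts gives
\begin{equation}\label{dQ}
\begin{split}
d\cQ_\eta&=-2\int\dot f\,\eta_f\wedge\omega^{[n-1]}-\int\dot\varphi\,\eta_f^2\wedge\omega^{[n-2]},\\
d\cL_\eta&=-\int\dot f\,\omega^{[n]}-\int\dot\varphi\,\eta_f\wedge\omega^{[n-1]},
\end{split}
\end{equation}
and
\begin{equation}\label{quad}
\cQ_\eta(\varphi,f+g)=\cQ_\eta(\varphi,f)-2\int g\,\eta_f\wedge\omega^{[n-1]}+\|\partial g\|^2 .
\end{equation}
Since $\theta$ is primitive, $b_\varphi$ minimizes $\cQ_{\theta_0}(\varphi,\cdot)$. Define
\[
\cE(\varphi,f)=\cQ_{\rho_0}(\varphi,f)+\cQ_{\theta_0}(\varphi,b_\varphi)+\bar\cS\,\cI(\varphi),\qquad
\widehat\cE(\varphi)=\inf_{f\le-F_\varphi}\cE(\varphi,f).
\]
Comparing differentials, using $\dot F=\Box\dot\varphi$, we get (cf.\ \cite[App.~A]{ALL})
\[
\cE(\varphi)=\cE(\varphi,-F),\qquad \cK=\cL_{\rho_0}(\varphi,-F)+\bar s\,\cI,\qquad \cP_\beta=\cQ_{\theta_0}(\varphi,b)-p_\beta\,\cI .
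\]
In particular $\widehat\cE\le\cE$.

Let $\gamma=c_1-\frac{\bar s}{n}\alpha$ be the primitive part of $c_1$, and $\vartheta$ the $\omega$-harmonic representative of $2\pi\gamma$. Write $\rho=\frac{\bar s}n\omega+\vartheta+\ddb h$ with $\int h\,\omega^{[n]}=0$. The next formula is due to Pali \cite{Pali} when $\alpha=c_1$ and $\beta=0$.

\begin{lemma}\label{l:decomp}
There is a constant $c$ such that $\cE=2\bar s\,\cK+\cP_\beta+\cP_\gamma+\|\partial h\|^2+c$. If $\bar s\ge0$, then $\widehat\cE\ge2\bar s\,\cK+\cP_\beta+\cP_\gamma+c$.
\end{lemma}

\begin{proof}
Let $f_*=-F-h$, so that $\rho_0+\ddb f_*=\frac{\bar s}n\omega+\vartheta$ has trace $\bar s$. By \eqref{quad},
\[
\cE(\varphi,f)=\cE(\varphi,f_*)-2\bar s\int(f+F)\,\omega^{[n]}+\|\partial(f-f_*)\|^2 .
\]
It therefore suffices to show that $\cE(\varphi,f_*)-2\bar s\,\cK-\cP_\beta-\cP_\gamma$ is constant. We have $\cL_{\rho_0}(\varphi,-F)=\cL_{\rho_0}(\varphi,f_*)$. When we differentiate by \eqref{dQ}, the terms containing $\dot f_*$, $|\vartheta|^2$ and $|\theta|^2$ cancel, so the gradient is a constant. This constant is zero, because the expression does not change when a constant is added to $\varphi$.
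\end{proof}

\section{Convexity along approximate geodesics}

Let $\Sigma=\{z\in\C/i\Z:\ 0\le t\le1\}$, where $t={\rm Re}\,z$. Let $X=M\times\Sigma$, with projection $\pi$ to $\Sigma$, and $\Omega_0=\omega_0+i\,dz\wedge d\bar z$. Fix $\varphi_0,\varphi_1\in\cH$. By \cite{Chen}, for $0<\eps\le1$ there is a unique smooth path $\Phi_t$ from $\varphi_0$ to $\varphi_1$ such that
\[
\Omega:=\omega_0+\ddb\Phi>0,\qquad \Omega^{n+1}=\eps\,\Omega_0^{n+1}\quad\text{on }X,
\]
and one has $|\Phi|\le C$ and $\Omega\le C\Omega_0$. In the estimates along this path, constants may depend on the boundary data but not on $\eps$.

With $\omega_t=\omega_{\Phi_t}$, the equation reads $(\ddot\Phi-|\partial\dot\Phi|^2)\,\omega_t^n=4\eps\,\omega_0^n$. Hence $\Phi$ is convex in $t$, and along the path
\begin{equation}\label{affine}
\cI''=O(\eps),\qquad \cI_m''=O(\eps),\qquad \cJ_\mu''\ge-C\eps ,
\end{equation}
where for $\cI_m$ the endpoints are assumed $\T$-invariant.

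Call a path $f_t$ of functions \emph{$\eta$-harmonic} if $\hat\eta=\eta+\ddb f$ satisfies $\tr_\Omega\hat\eta=0$ on $X$. By solving a Dirichlet problem, one finds such a path with any given endpoints.

\begin{lemma}\label{l:convex}
If $f_t$ is $\eta$-harmonic, then $\cQ_\eta(\Phi_t,f_t)$ is convex and $\cL_\eta(\Phi_t,f_t)$ is affine in $t$.
\end{lemma}

\begin{proof}
Both functions are fibre integrals, and $\ddb$ commutes with $\pi_*$. The sums telescope, and $\eta^2\wedge\omega_0^{n-1}=\eta\wedge\omega_0^n=0$, so
\[
\ddb\,\cQ_\eta=-\pi_*(\hat\eta^2\wedge\Omega^{[n-1]})=\pi_*(|\hat\eta|_\Omega^2\,\Omega^{[n+1]})\ge0,\qquad \ddb\,\cL_\eta=-\pi_*(\hat\eta\wedge\Omega^{[n]})=0.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:compare}
Let $F_t=F_{\Phi_t}$, and let $f_t$ be $\rho_0$-harmonic, with fixed endpoints satisfying $f_t+F_t\le0$ for $t=0,1$. Then $f_t+F_t\le C\eps\,t(1-t)$ for all small $\eps$.
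\end{lemma}

\begin{proof}
Choose $A\ge1$ with $\rho_0\le(A-1)\omega_0$. For small $\eps$,
\[
\Box_\Omega(f-A\Phi+2At^2)\ge\tr_\Omega\Omega_0-A(n+1)\ge(n+1)\big(\eps^{-1/(n+1)}-A\big)>0,
\]
so $f\le C$ by the maximum principle.

The Ricci form of $\Omega$ is $\rho_0$, and $|dz|^2_\Omega=e^F/\eps$. Let $e$ be a unit $(1,0)$-vector which is $\Omega$-orthogonal to the fibres of $\pi$. Bochner's formula for the holomorphic form $dz$ gives $\Box_\Omega F\ge{\rm Ric}_\Omega(e,\bar e)=\tr_\Omega\rho_0-\tr_{\omega_t}\rho_0$. Hence
\[
\Box_\Omega(f+F)\ge-\tr_{\omega_t}\rho_0 .
\]
On the set $\{f+F>0\}$ we have $F\ge-C$. Together with $\omega_t\le C\omega_0$, this gives $\omega_t\ge C^{-1}\omega_0$ there. So on this set
\[
\Box_\Omega\big(f+F-C'\eps\,t(1-t)\big)\ge-C+\tfrac12C'e^F>0
\]
if $C'$ is large. Therefore $f+F-C'\eps\,t(1-t)$ has no positive maximum.
\end{proof}

\begin{prop}\label{p:tangent}
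Let $\cG$ be $\cK$, or $\cP_\beta$, or $\cE+2\lambda\cK+a\cJ_\mu+\cI_m$. In the last case assume that $a\ge0$, that $s_{\varphi_0}+\lambda\ge0$, that $m$ has mean zero, and that $\varphi_0,\varphi_1\in\cH^\T$ if $m\ne0$. If $g$ is the gradient of $\cG$ at $\varphi_0$, then
\[
\cG(\varphi_1)\ge\cG(\varphi_0)-(\max g)\big(\cJ(\varphi_1)+V\osc\varphi_0\big).
\]
When $\lambda=0$, the term $\cE(\varphi_1)$ on the left can be replaced by $\widehat\cE(\varphi_1)$.
\end{prop}

\begin{proof}
Consider the last case. Let $f_t$ be the $\rho_0$-harmonic path from $-F_{\varphi_0}$ to $-F_{\varphi_1}$, and $b_t$ the $\theta_0$-harmonic path from $b_{\varphi_0}$ to $b_{\varphi_1}$. Put
\[
E(t)=(\cQ_{\rho_0}+2\lambda\cL_{\rho_0})(\Phi_t,f_t)+\cQ_{\theta_0}(\Phi_t,b_t)+\big((\bar\cS+2\lambda\bar s)\cI+a\cJ_\mu+\cI_m\big)(\Phi_t).
\]
Then $E(0)=\cG(\varphi_0)$ and $E(1)=\cG(\varphi_1)$. By Lemma~\ref{l:convex} and \eqref{affine}, $E''\ge-C\eps$. Lemma~\ref{l:compare} gives $\dot f+\dot F\le C\eps$ at $t=0$. So by \eqref{dQ}, with all integrals taken against $\omega_{\varphi_0}^{[n]}$,
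\[
E'(0)=\int\dot\Phi_0\,g-2\int(\dot f+\dot F)(s_{\varphi_0}+\lambda)\ge\int\dot\Phi_0\,g-C\eps .
\]
Let $c=\sup(\varphi_1-\varphi_0)$. Convexity of $\Phi$ gives $\dot\Phi_0\le c$. As $g$ has mean zero, it follows that $\int\dot\Phi_0\,g\ge-(\max g)\int(c-\dot\Phi_0)$. By \eqref{affine},
\[
\int(c-\dot\Phi_0)=Vc-\cI(\varphi_1)+\cI(\varphi_0)+O(\eps)\le\cJ(\varphi_1)+V\osc\varphi_0+O(\eps).
\]
Now let $\eps\to0$.

For $\cK$ and $\cP_\beta$, apply the same argument to $\cL_{\rho_0}+\bar s\,\cI$ and to $\cQ_{\theta_0}-p_\beta\cI$. For the final assertion, take an arbitrary $f_1\le-F_{\varphi_1}$ as the endpoint of $f_t$.
\end{proof}

When $\lambda=a=m=0$, Lemma~\ref{l:compare} and \eqref{quad} give $\widehat\cE(\Phi_t)\le\cE(\Phi_t,f_t-C\eps)\le E(t)+O(\eps)$. Thus
\begin{equation}\label{hatconvex}
\widehat\cE(\Phi_t)\le(1-t)\,\cE(\varphi_0)+t\,\cE(\varphi_1)+C\eps .
\end{equation}

\begin{cor}\label{c:entropy}
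If $\bar s>0$, there is a constant $C$ such that, on $\cH$,
\[
2\bar s\Ent+\|\partial h\|^2\le\cE+C(1+\cJ),\qquad 2\bar s\Ent\le\widehat\cE+C(1+\cJ).
\]
\end{cor}

\begin{proof}
Proposition~\ref{p:tangent} with $\varphi_0=0$ gives $\cP_\beta,\cP_\gamma\ge-C\cJ$. Combine this with Lemma~\ref{l:decomp} and \eqref{standard}.
\end{proof}

\section{Uniqueness and coercivity: Proof of Theorem~\ref{thm:nec}}

Part (a) is Proposition~\ref{p:tangent} with $\cG=\cE$ and $g=0$. By (F1) we may assume in the rest of this section that $\omega_0$ is a solution. Then $\cE\ge0$, and $\cE$ is $\T^\C$-invariant.

\begin{lemma}\label{l:minseq}
Let $\psi_j\in\cH^\T$ satisfy $\cJ(\psi_j)\le C$, $\limsup\widehat\cE(\psi_j)\le0$, and $\cI_m(\psi_j)\to0$ for all $m\in\mathfrak m$. Then $\cJ(\psi_j)\to0$.
\end{lemma}

\begin{proof}
Since $\cI(\psi_j)\to0$, the numbers $\sup\psi_j$ are bounded. Passing to a subsequence, we may assume that $\psi_j$ converges in $L^1$ to a $\T$-invariant $\omega_0$-plurisubharmonic function $\psi$. By Hartogs' lemma, it suffices to show that $\psi=0$.

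We first use approximate solutions, as in \cite{BB}. Let $\mu$ be any $\T$-invariant volume form of mass $V$. Choose $m\in\mathfrak m$ of mean zero such that $g=\mu/\omega_0^{[n]}-1+m$ is $L^2$-orthogonal to $\mathfrak m$. Let $L$ be the linearization of $\cS$ at $0$; it is self-adjoint, being minus the Hessian of $\cE$. By (F3), $s_0>0$ and the maximality of $\T$, its kernel on $\T$-invariant functions is $\mathfrak m$. So we can solve $Lw=g$ with $w$ invariant.

For small $r>0$, the potential $rw$ has positive scalar curvature. Both the value and the gradient of $\cE+r(\cJ_\mu+\cI_m)$ at $rw$ are $O(r^2)$. Proposition~\ref{p:tangent} gives
\[
\widehat\cE(\psi_j)+r\big(\cJ_\mu(\psi_j)+\cI_m(\psi_j)\big)\ge-Cr^2,
\]
with $C$ independent of $j$ and $r$. Letting $j\to\infty$ and then $r\to0$, we obtain $\int\psi\,\mu\ge0$. As $\mu$ is arbitrary, $\psi\ge0$.

In particular $\psi$ is bounded, so $e^{-p\psi_j}\to e^{-p\psi}\le1$ in $L^1$ for every $p>0$, by \cite[Thm.~0.2]{DK}. Corollary~\ref{c:entropy} bounds $\Ent(\psi_j)$, and Jensen's inequality gives
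\[
-p\int\psi_j\,\omega_{\psi_j}^{[n]}\le\Ent(\psi_j)+V\log\Big(\frac1V\int e^{-p\psi_j}\omega_0^{[n]}\Big)\le C+o(1).
\]
Since $p$ is arbitrary, $(I-J)(\psi_j)=\cI(\psi_j)-\int\psi_j\,\omega_{\psi_j}^{[n]}$ tends to $0$. By \eqref{standard}, so does $J(\psi_j)$. Hence $\int\psi\,\omega_0^{[n]}=0$, and $\psi=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nec}(b) and (c)]
Let $\cH^0=\{\varphi\in\cH^\T:\cI_m(\varphi)=0\ \text{for all }m\in\mathfrak m\}$. For $m'\in\mathfrak m$, the flow $\dot\varphi=m'_\varphi$ moves $\omega_\varphi$ along a one-parameter subgroup of $\T^\C$. It changes $\cI_m$ at the constant rate $\int mm'\omega_0^{[n]}$. This pairing is non-degenerate, so every $\T^\C$-orbit of invariant metrics has a potential in $\cH^0$.

By (F1), any second solution can thus be moved to some $\psi\in\cH^0$, and $\cE(\psi)=0$ by (a). Lemma~\ref{l:minseq}, applied to the constant sequence, gives $\cJ(\psi)=0$. So $\psi=0$, which proves (b).

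If (c) fails, there are $\varphi_j\in\cH^0$ with $l_j:=\cJ(\varphi_j)\ge1$ and $\cE(\varphi_j)\le l_j/j$. Let $\Phi$ be the $\eps$-geodesic from $0$ to $\varphi_j$. Then
\[
\varphi_j-(1-t)\sup\varphi_j-C_j\eps\,t(1-t)\le\Phi_t\le t\varphi_j .
\]
Indeed, the left side is a subsolution of the Dirichlet problem for large $C_j$, and $\Phi$ is convex in $t$. With \eqref{affine}, this gives $\cJ(\Phi_t)=t\,l_j+O(\eps)$ and $\cI_m(\Phi_t)=O(\eps)$.

Put $\psi_j=\Phi_{1/l_j}$, with $\eps$ small enough depending on $j$. Then $\cJ(\psi_j)\to1$ and $\cI_m(\psi_j)\to0$, while $\widehat\cE(\psi_j)\le2/j$ by \eqref{hatconvex}. This contradicts Lemma~\ref{l:minseq}.
\end{proof}

\section{A priori estimates in complex dimension 2}

From now on $n=2$, $\bar\cS\ge0$ and $\bar s>0$. For $\lambda\ge0$, put $a_\lambda=2\lambda\bar s+\lambda^2$ and
\[
\cE_\lambda=\cE+2\lambda\cK+a_\lambda\cJ_\mu .
\]
The critical points of $\cE_\lambda$ are the solutions of
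\begin{equation}\label{path}
-2\Box s+(s+\lambda)^2=|\rho|^2+|\theta|^2+\bar\cS+q,\qquad q:=a_\lambda\,\mu/\omega^{[2]}\ge0 .
\end{equation}

\begin{thm}\label{thm:estimate}
Fix $\mu$, $\lambda_0$ and $K$. Let $\varphi$ solve \eqref{path} with $0\le\lambda\le\lambda_0$, and assume
\[
s+\lambda\ge0,\qquad\sup\varphi=0,\qquad\cJ(\varphi)\le K,\qquad\cE(\varphi)\le K .
\]
Then $\omega\ge C^{-1}\omega_0$ and $\|\varphi\|_{C^k}\le C_k$ for all $k$, with constants independent of $\varphi$ and $\lambda$.
\end{thm}

The proof occupies this section, and all constants in it are uniform in this sense. We put
\[
v=s+\lambda+1\ge1,\qquad \nu=\partial\log v,\qquad \tau=\tr_\omega\omega_0 .
\]
Note that $|s|\le Cv$, $e^{-F}\le\tau^2$ and $q\le C\tau^2$. Also $\int(v+\tau)\,\omega^{[2]}\le C$, for cohomological reasons.

\subsection{Integral estimates}

\begin{lemma}\label{l:energy}
The quantities $\Ent(\varphi)$, $\|\partial\varphi\|$, $\|\partial\varphi\|_0$, $\|\partial b\|$ and $\|\partial F\|$ are bounded.
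\end{lemma}

\begin{proof}
Corollary~\ref{c:entropy} bounds $\Ent$ and $\|\partial h\|$. Integration by parts bounds $\|\partial\varphi\|^2+\|\partial\varphi\|_0^2$ by $C\cJ$. Since $\cQ_{\theta_0}(\varphi,0)=-\int\varphi\,\theta_0^2\le0$, formula \eqref{quad} gives $\|\partial b\|^2\le p_\beta\cJ-\cP_\beta\le C\cJ$. The same holds for the function $b'$ defined by $\vartheta=\vartheta_0+\ddb b'$. Finally, $-F=\frac{\bar s}2\varphi+b'+h-h_0$ up to a constant, and $\|\partial h_0\|^2\le C\int\omega_0\wedge\omega$.
\end{proof}

Next we factorize the equation. Let $\kappa_{1,2}=\lambda\pm\sqrt{(\lambda^2+\bar\cS)/2}$, and consider the closed complex $(1,1)$-forms
\[
A_1=\rho+\kappa_1\omega+i\theta,\qquad A_2=\rho+\kappa_2\omega-i\theta .
\]
As $\kappa_1+\kappa_2=2\lambda$, $2\kappa_1\kappa_2=\lambda^2-\bar\cS$ and $\theta\wedge\omega=0$, equation \eqref{path} becomes
\begin{equation}\label{anomaly}
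2\ddb(v\omega)=A_1\wedge A_2-a_\lambda\mu .
\end{equation}
Define $A_j^0$ in the same way from $\omega_0$. Let $v_0$ be the function of mean zero solving the linear equation $2\ddb(v_0\omega_0)=A_1^0\wedge A_2^0-a_\lambda\mu$, whose right side has integral zero. These reference data are bounded in $C^\infty$.

We have $A_j=A_j^0+\ddb u_j$, where
\[
u_1=-F+\kappa_1\varphi+ib+{\rm const},\qquad u_2=\bar u_1+(\kappa_2-\kappa_1)\varphi,\qquad\int u_1\,\omega_0^2=0 .
\]
By Lemma~\ref{l:energy}, $\int|du_j|^2\omega^{[2]}\le C$. Put $H=-2i\,\partial v\wedge\omega$ and $H^0=-2i\,\partial v_0\wedge\omega_0$.

\begin{lemma}\label{l:Z}
There is a smooth $(2,0)$-form $Z$ such that $\int|Z|_0^{1/2}\,\omega_0^{[2]}\le C$ and
\begin{equation}\label{Z}
\db Z+H-H^0+i\partial u_1\wedge A_2+i\partial u_2\wedge A_1^0=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let
\[
\Psi'=2v\omega+i\partial u_1\wedge\db u_2,\qquad \Psi=\Psi'-2v_0\omega_0-u_1A_2^0-u_2A_1^0 .
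\]
Then \eqref{Z} reads $\db Z=i\partial\Psi$, and \eqref{anomaly} gives $\partial\db\Psi=0$. The form $\partial\Psi$ is thus $\db$-closed and orthogonal to the harmonic forms. So $Z=i\,\db^*\mathbb G_0\,\partial\Psi$ is a solution, where the adjoint and the Green operator $\mathbb G_0$ are those of $\omega_0$.

The map $\Psi\mapsto Z$ is a fixed pseudodifferential operator of order zero. By Calder\'on--Zygmund theory it is bounded from $L^1$ to weak $L^1$, hence to $L^{1/2}$. It remains to bound $\Psi$ in $L^1(\omega_0)$.

Let $y=\|\partial u_1\|_0=\|\partial\bar u_1\|_0$. Since $\int\Psi\wedge\ddb\varphi=0$,
\[
\int\Psi'\wedge\omega_0=\int\Psi'\wedge\omega+\int(\Psi-\Psi')\wedge\ddb\varphi .
\]
The first term on the right is bounded. After one integration by parts, the second is bounded by $C(1+y)\|\partial\varphi\|_0\le C(1+y)$. The real part of the left side is at least $2\int v\,\omega\wedge\omega_0+y^2-Cy$. Hence $y$ and $\int v\,\omega\wedge\omega_0$ are bounded. Together with the Poincar\'e inequality for $\omega_0$, this bounds each term of $\Psi$ in $L^1(\omega_0)$.
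\end{proof}

\subsection{An almost Hermite--Einstein metric}
On $E=E_0\oplus E_1\oplus E_2$, where $E_p=\Lambda^{p,0}$, consider the Dolbeault type operator and the Hermitian metric
\[
D(f,\xi,\zeta)=(\db f,\ \db\xi+fA_1,\ \db\zeta+A_2\wedge\xi+fH),\qquad
|(f,\xi,\zeta)|^2=v|f|^2+\frac{|\xi|^2}2+\frac{|\zeta|^2}{4v}.
\]
The operator $D$ is not integrable when $\lambda>0$. It is nevertheless the $(0,1)$-part of a unique unitary connection $\nabla^E$. Let $\cR=\sum_k[\nabla^E_{\bar k},\nabla^E_k]$ be the trace of its curvature in an $\omega$-unitary frame, and let $\pi_p$ be the projection onto $E_p$.

\begin{lemma}\label{l:curv}
$\displaystyle\cR=\frac s2\,{\rm Id}+\frac q{2v}(\pi_2-\pi_0)+O\Big(1+\frac{|\rho|}v+\frac{|\nu|}{\sqrt v}\Big)$.
\end{lemma}

\begin{proof}
Take a coframe with $\omega=i\sum e_k\wedge\bar e_k$, so that $e_1$, $e_2$ and $e_1\wedge e_2$ have norm one. A form $A=i\sum A_{j\bar k}e_j\wedge\bar e_k$ acts on $\Lambda^{1,0}$ by $Ae_k=\sum_jA_{j\bar k}e_j$; in this proof, products of such forms are compositions.

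Let $\nabla$ be the direct sum of the Chern connections of the $E_p$, with the above metrics. Write $\nabla^E_{\bar k}=\nabla_{\bar k}+B_k$, so that $\nabla_k^E=\nabla_k-B_k^*$. Then
\[
\cR={\rm diag}\big(\Box\log v,\ \rho,\ s-\Box\log v\big)-Y-Y^*+\sum_k(B_k^*B_k-B_kB_k^*),\qquad Y=\sum_k\nabla_kB_k .
\]
We express all blocks in the components $(\sqrt vf,\ \xi/\sqrt2,\ \zeta/(2\sqrt v))$, in which the metric is the standard one. The non-zero blocks of $B_k$ are
\[
B_k^{10}=-\frac{i}{\sqrt{2v}}A_1e_k,\qquad B_k^{21}\xi=-\frac{i}{\sqrt{2v}}(A_2e_k)\wedge\xi,\qquad B_k^{20}=\nu\wedge e_k .
\]
In the original components, $\nabla_k$ differs from the Levi-Civita derivative by $-\nu_k$ on ${\rm Hom}(E_0,E_1)$ and ${\rm Hom}(E_1,E_2)$, and by $-2\nu_k$ on ${\rm Hom}(E_0,E_2)$. As $A_j$ is closed, $\sum_k(\nabla_kA_j)e_k=\partial\tr A_j=v\nu$. Hence
\[
Y^{10}=-\frac i{\sqrt{2v}}(v-A_1)\nu,\qquad Y^{21}\xi=-\frac i{\sqrt{2v}}\big((v-A_2)\nu\big)\wedge\xi,\qquad Y^{20}=0 .
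\]
The last equality holds because $\nabla_k\nabla_jv$ and $\nu_k\nu_j$ are symmetric in $j,k$.

\emph{Off-diagonal blocks.} We have $\cR^{20}=0$. Next, $A_2^*=A_1+\kappa_2-\kappa_1$ and $\tr A_j=s+2\kappa_j$. In dimension $2$, any endomorphism $A$ satisfies $A\nu\wedge\xi+\nu\wedge A\xi=(\tr A)\,\nu\wedge\xi$. Since $v-s-2\lambda=1-\lambda$, we get
\begin{align*}
\cR^{10}&=-Y^{10}+\sum_k(B_k^{21})^*B_k^{20}=\frac i{\sqrt{2v}}\big(v-A_1+A_2^*-\tr A_2^*\big)\nu=\frac{i(1-\lambda)}{\sqrt{2v}}\,\nu,\\
\cR^{21}\xi&=-Y^{21}\xi-\sum_kB_k^{20}(B_k^{10})^*\xi\\
&=\frac i{\sqrt{2v}}\big(v\nu\wedge\xi-A_2\nu\wedge\xi-\nu\wedge A_1^*\xi\big)=\frac{i(1-\lambda)}{\sqrt{2v}}\,\nu\wedge\xi .
\end{align*}

\emph{Diagonal blocks.} We have $|A_j|^2=|\rho|^2+|\theta|^2+O(v)$, and \eqref{path} gives
\begin{equation}\label{boxv}
2\Box v=s^2-|\rho|^2-|\theta|^2-q+O(v),\qquad s^2=sv+O(v).
\end{equation}
Therefore
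\begin{align*}
\cR^{00}&=\Box\log v+|\nu|^2+\frac{|A_1|^2}{2v}=\frac s2-\frac q{2v}+O(1),\\
\cR^{22}&=s-\Box\log v-|\nu|^2-\frac{|A_2|^2}{2v}=\frac s2+\frac q{2v}+O(1).
\end{align*}
In $A_1A_1^*+A_2A_2^*$ the commutators $[\rho,\theta]$ cancel, which leaves $2\rho^2+2\theta^2+4\lambda\rho+O(1)$. By the Cayley--Hamilton theorem, $2\rho^2=2s\rho-s^2+|\rho|^2$ and $2\theta^2=|\theta|^2$. Thus
\[
\cR^{11}=\rho+\frac{|A_2|^2-A_2A_2^*-A_1A_1^*}{2v}=\frac s2+\frac{1-\lambda}v\,\rho+O(1).\qedhere
\]
\end{proof}

Let $E^0$ be the same bundle, with the metric $|f|^2+|\xi|_0^2+|\zeta|_0^2$ and the operator $D^0$ built from $A_1^0,A_2^0,H^0$. Define $G:E^0\to E$ by
\[
G(f,\xi,\zeta)=(f,\ \xi+if\,\partial u_1,\ \zeta+i\partial u_2\wedge\xi+fZ).
\]
Then $DG=GD^0$. Indeed, the blocks $(1,0)$ and $(2,1)$ of this identity say that $A_j=A_j^0+\ddb u_j$, and the block $(2,0)$ is \eqref{Z}. The Hilbert--Schmidt norm of $G$ satisfies
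\begin{equation}\label{normG}
v+\frac\tau2\le|G|^2\le v+|\partial u_1|^2+\tau(1+|\partial u_2|^2)+\tau^2(1+|Z|_0^2).
\end{equation}

\begin{prop}\label{p:sub}
The function $W=2\log|G|^2+F+2/v$ satisfies
\[
W\ge F,\qquad \Box W\ge-C_0(1+\tau),\qquad\int\max(W,0)\,\omega^{[2]}\le C .
\]
\end{prop}

\begin{proof}
The first inequality holds because $|G|\ge1$.

Let $\cR_0=O(\tau)$ be the $\omega$-trace of the curvature of $E^0$. Since $\nabla^{0,1}G=0$, Bochner's formula gives $\Box|G|^2=|\nabla^{1,0}G|^2+\langle\cR G-G\cR_0,G\rangle$, while $|\partial|G|^2|\le|\nabla^{1,0}G||G|$. Neither fact uses integrability. As $|\pi_0G|^2=v$, Lemma~\ref{l:curv} yields
\[
\Box\log|G|^2\ge\frac s2-\frac q{2|G|^2}-C\Big(1+\tau+\frac{|\rho|}v+\frac{|\nu|}{\sqrt v}\Big).
\]
Here $q/|G|^2\le C\tau$ by \eqref{normG}. The term $s/2$ is cancelled using $\Box F=\tr_\omega\rho_0-s$. The last two errors are absorbed by
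\[
\Box\frac1v=\frac{2|\nu|^2}v-\frac{\Box v}{v^2}\ge\frac{2|\nu|^2}v+\frac{|\rho|^2}{2v^2}-C,
\]
which follows from \eqref{boxv}. This proves the second inequality.

The functions $\max(F,0)$, $v$, $\tau$ and $|\partial u_j|^2$ have bounded integrals against $\omega^{[2]}$. So does $x=\frac12\log(1+|Z|_0)$, by Young's inequality $xe^F\le Fe^F+e^x$ and Lemmas~\ref{l:energy} and \ref{l:Z}. The third inequality now follows from \eqref{normG}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:estimate}}
We first bound $W$, following \cite{CC}. Let $g=1+\log(1+e^W)$. Its mean $\bar g$ with respect to $\omega^{[2]}$ lies in $[1,C]$. By Yau's theorem there is $\psi\in\cH$ with $\omega_\psi^2=(g/\bar g)\,\omega^2$ and $\sup\psi=0$. Then $\Box\psi\ge2\sqrt{g/\bar g}-\tau$ and $\Box\varphi=2-\tau$. For $0<\eps<1$, the function $U=W+\eps\psi-(C_0+2)\varphi$ thus satisfies
\begin{equation}\label{boxU}
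\Box U\ge\tau+2\eps\sqrt{g/\bar g}-C .
\end{equation}

Take a coordinate ball $\{|z|\le1\}$ of uniform size in a uniformizing chart, centred at a maximum point of $U$. Fix a uniform $r\in(0,1)$ with $r\,\ddb|z|^2\le\omega_0$, and put $w=r|z|^2-U$. Then $w\ge w(0)+r$ on the boundary. Let $P$ be the set of points at which $w$ has a supporting hyperplane from below of slope less than $r/2$. The Alexandrov--Bakelman--Pucci inequality, in the form \cite[Prop.~11]{Sz}, states that $\int_P\det D^2w\ge cr^4$.

On $P$ we have $U\ge\max U-1$ and $D^2w\ge0$. By \eqref{boxU}, $0\le\Box w\le C-2\eps\sqrt{g/\bar g}$ on $P$. Hence $F\le W\le C_\eps$ on $P$, and there
\[
\det D^2w\le C(\det w_{j\bar k})^2\le Ce^{2F}(\Box w)^4\le C_\eps .
\]
So $P$ has Lebesgue measure at least $1/C_\eps$. On $P$ we also have $\max U\le C_\eps-(C_0+2)\varphi$. Since $\varphi$ is bounded in $L^1(\omega_0)$, integration over $P$ gives $\max U\le C_\eps$.

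It follows that $F\le W\le C_\eps-\eps\psi$ on $M$. Thus $\omega^2$ and $\omega_\psi^2$ are both at most $C_\eps e^{-2\eps\psi}\omega_0^2$. By \cite{Tian} we can fix $\eps$ so that $\int e^{-6\eps\psi}\omega_0^2\le C$. The two densities are then bounded in $L^3$. Yau's $L^\infty$ estimate, which only requires an $L^p$ bound with $p>n$, shows that $\varphi$ and $\psi$ are bounded. Therefore $F\le W\le C$.

Since $s\ge-\lambda_0$, we have $\Box(F+A\varphi)\le C-\tau$ for a large constant $A$. At a minimum of $F+A\varphi$ this gives $e^{-F}\le\tau^2\le C$, so $F\ge-C$ everywhere. Hence $|G|\le C$, and \eqref{normG} bounds $v$ and $\tau$. We have proved
\[
C^{-1}\omega_0\le\omega\le C\omega_0,\qquad|s|\le C .
\]

Now $\Box F=\tr_\omega\rho_0-s$ and $\Box b=-\tr_\omega\theta_0$ are bounded; normalize $b$ to have mean zero. The Krylov--Safonov estimate bounds $F$ in some $C^{a}$. The $C^{2,a}$ estimate for the complex Monge--Amp\`ere equation with bounded Laplacian and positive H\"older density \cite{Wang} then bounds $\omega$ in a H\"older space. By $W^{2,p}$ estimates for $F$ and $b$, the forms $\rho$ and $\theta$ are bounded in every $L^p$. So \eqref{path} bounds $s$ in every $W^{2,p}$. Schauder estimates, applied in turn to the equations for $F$, $\varphi$, $b$ and $s$, give all the higher order bounds. \qed

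\section{The continuity method: Proof of Theorem~\ref{thm:main}}

Necessity follows from Theorem~\ref{thm:nec}. Conversely, assume that $\cE$ is coercive and that $\omega'\in2\pi\alpha$ has positive scalar curvature $2s'$. Then $\bar s>0$, and $\cE$ is $\T^\C$-invariant by (F2).

\emph{The starting point.} For $\lambda_0$ large, we have $s_0+\lambda_0>0$, and
\[
\mu:=a_{\lambda_0}^{-1}\big(\cS(\omega_0)-\bar\cS+2\lambda_0s_0+\lambda_0^2\big)\,\omega_0^{[2]}
\]
is a positive $\T$-invariant volume form of mass $V$. Fix this $\mu$. Let $\Lambda$ be the set of $\lambda\in(0,\lambda_0]$ for which \eqref{path} has a solution $\varphi_\lambda\in\cH^\T$ with $s+\lambda>0$. By the choice of $\mu$, we have $\lambda_0\in\Lambda$, with $\varphi_{\lambda_0}=0$.

\emph{Openness.} By (F3), the Hessian of $\cE_\lambda$ at the critical point $\varphi_\lambda$ is at least
\[
2\int(s+\lambda)|\mathcal D\dot\varphi|^2\omega^{[2]}+a_\lambda\int|\partial\dot\varphi|^2\mu ,
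\]
so its kernel consists of the constants. Consider the map which sends $\varphi$ to $e^F$ times the gradient of $\cE_\lambda$. It maps invariant $C^{6,a}$ potentials modulo constants to invariant $C^{a}$ functions of $\omega_0$-mean zero. Its linearization at $\varphi_\lambda$ is injective, and is a compact perturbation of $-2e^F\Box^3$, so it is invertible. The implicit function theorem and elliptic regularity show that $\Lambda$ is open.

\emph{Uniform bounds.} Write $\cE_\lambda=\cE+\lambda\cN_\lambda$, where $\cN_\lambda=2\cK+(2\bar s+\lambda)\cJ_\mu$. Proposition~\ref{p:tangent}, applied to $\cK$ at $\omega'$, gives $\cK\ge-(\bar s-\min s')\cJ-C$. Hence
\begin{equation}\label{N}
\cN_\lambda\ge2(\min s')\,\cJ-C\qquad\text{for }0\le\lambda\le\lambda_0 .
\end{equation}
Let $\lambda\in\Lambda$. By Proposition~\ref{p:tangent} again, $\varphi_\lambda$ is a global minimum of $\cE_\lambda$. In particular $\cE_\lambda(\varphi_\lambda)\le0$, so $\cE(\varphi_\lambda)\le C$ by \eqref{N}.

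By coercivity, some $\psi$ in the $\T^\C$-orbit of $\varphi_\lambda$ has $\cJ(\psi)\le C$. As $\cE(\psi)=\cE(\varphi_\lambda)$, Corollary~\ref{c:entropy} and \eqref{standard} give $\cN_\lambda(\psi)\le C$. Since $\lambda>0$, the inequality $\cE_\lambda(\varphi_\lambda)\le\cE_\lambda(\psi)$ means that $\cN_\lambda(\varphi_\lambda)\le\cN_\lambda(\psi)$. By \eqref{N}, we conclude that $\cJ(\varphi_\lambda)\le C$, with $C$ independent of $\lambda\in\Lambda$.

\emph{Closedness.} Let $\lambda_j\in\Lambda$ tend to $\lambda\in[0,\lambda_0]$, and normalize $\sup\varphi_{\lambda_j}=0$. By Theorem~\ref{thm:estimate}, a subsequence converges smoothly to a solution of \eqref{path} with $u:=s+\lambda\ge0$. Since $\bar\cS\ge0$, we have $-2\Box u+u^2\ge0$. The mean of $u$ is positive, so $u>0$ by the strong maximum principle. Thus $\Lambda=(0,\lambda_0]$, and the limit $\lambda=0$ is a solution of \eqref{PDE}. \qed

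\section{Applications to regular BHE 3-folds: Proof of Theorem~\ref{thm:examples}}

\subsection{A numerical criterion}
For a class $\beta$ with $\alpha\cdot\beta=0$, put
\[
k(\beta)=\inf\{k>0:\ k\alpha\pm\beta\text{ are both K\"ahler}\},\qquad e(\beta)=k(\beta)^2+\frac{\beta^2}{\alpha^2}.
\]

\begin{prop}\label{p:criterion}
Let $M,\alpha,\beta$ be as in Theorem~\ref{thm:main}, and suppose that $2\pi\alpha$ contains a metric of positive scalar curvature. If $\cK\ge\varsigma\cJ-C$ on $\cH$ for a number $\varsigma$ with $\bar s\,\varsigma>e(\beta)+e(\gamma)$, then \eqref{PDE} has a solution in $2\pi\alpha$.
\end{prop}

\begin{proof}
Let $k>k(\beta)$. The K\"ahler classes $2\pi(\alpha\pm\beta/k)$ have the same volume. By Yau's theorem they contain K\"ahler forms $\eta_\pm$ with $\eta_+^2=\eta_-^2$. Put $\omega'=\frac12(\eta_++\eta_-)$ and $\theta'=\frac k2(\eta_+-\eta_-)$. Then $\theta'\wedge\omega'=0$, so $\theta'$ is the $\omega'$-harmonic representative of $2\pi\beta$. Moreover $-k\omega'<\theta'<k\omega'$, so $|\theta'|^2_{\omega'}\le2k^2$.

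As $p_\beta=-2\beta^2/\alpha^2$, Proposition~\ref{p:tangent} at $\omega'$ gives $\cP_\beta\ge-2(k^2+\beta^2/\alpha^2)\cJ-C$. The same applies to $\gamma$. By Lemma~\ref{l:decomp}, $\cE\ge\eps\cJ-C$ for some $\eps>0$, and Theorem~\ref{thm:main} applies.
\end{proof}

For $M$ smooth and $\alpha$ rational, we use two known bounds for the entropy. The first is $\Ent\ge aI-C_a$ for every $a$ smaller than the global log canonical threshold $\lct(\alpha)$, see \cite{Tian} and \cite[App.~A]{CS}. The second is $\Ent\ge a(I-J)-C_a$, which holds for $a<\delta(\alpha)$ and fails for $a>\delta(\alpha)$, where $\delta$ is the Fujita--Odaka invariant \cite{Zhang}. By \eqref{standard}, $\delta\ge\frac32\lct$.

\subsection{Del Pezzo surfaces}
\begin{proof}[Proof of Theorem~\ref{thm:examples}(a)]
Here $\bar s=2$ and $\gamma=0$, and a metric of positive scalar curvature exists by Yau's theorem. On the sphere $\beta^2=-d$, the condition of Proposition~\ref{p:criterion} reads
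\begin{equation}\label{dP}
k(\beta)^2<1+2\varsigma .
\end{equation}
We have $\cK=\Ent-(I-J)+O(1)$ and $I-J\ge J/2$. So if $\delta>1$, any $\varsigma<(\delta-1)/2$ is allowed, and $k(\beta)^2<\delta$ suffices. By \cite[Ch.~2]{Fano},
\[
\delta\ge\tfrac{15}7,\ \tfrac95,\ \tfrac32,\ \tfrac43\qquad\text{for }d=1,2,3,4\text{ respectively}.
\]

The cone of curves is spanned by the $(-1)$-curves $\ell$, so $k(\beta)=\max_\ell|\beta\cdot\ell|$. The projection of $\ell$ to the negative definite space $c_1^\perp$ has square $-1-1/d$. Hence
\begin{equation}\label{CS}
(x\cdot\ell)^2\le-(1+1/d)\,x^2\qquad\text{for }x\in c_1^\perp .
\end{equation}
Write $M$ as a blow-up of $\PP^2$, with line class $L$ and exceptional classes $\ell_i$, and let $r=\ell_1-\ell_2$. Then $r^2=-2$. For $d\ge2$, \eqref{CS} and integrality give $|r\cdot\ell|\le1$.

\smallskip\noindent
{\bf Degree 1.} By \eqref{CS}, every $\beta$ in the sphere has $k(\beta)^2\le2<\frac{15}7$.

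\smallskip\noindent
{\bf Degree 2.} Take $\beta=r$. Then $k(\beta)=1$.

\smallskip\noindent
{\bf Degree 3.} Take $\beta=\sqrt{3/2}\,r$, so that $k(\beta)^2=\frac32$. We have $\lct\ge\frac23$ by \cite{Cheltsov}. Averaging the two entropy bounds gives, for every $\eps>0$,
\[
\cK\ge\tfrac34(I-J)+\tfrac13I-(I-J)-\eps J-C=\tfrac1{12}(I-J)+(\tfrac13-\eps)J-C\ge(\tfrac38-\eps)J-C .
\]
So \eqref{dP} holds.

\smallskip\noindent
{\bf Degree 4.} Take $\beta=2(L-\ell_1)-c_1$, which lies on the sphere. The classes $c_1+\beta=2(L-\ell_1)$ and $c_1-\beta=2(2L-\ell_2-\dots-\ell_5)$ are nef, so $k(\beta)\le1$.

\smallskip
Condition \eqref{dP} is open in $\beta$, which proves the first assertion. The rational directions are dense in the sphere. For $\beta$ in such a direction, let $N\to M$ be the principal $2$-torus bundle whose Chern classes form a basis of the primitive lattice $H^2(M,\Z)\cap{\rm span}_\R(c_1,\beta)$. By \cite{ABLS}, $N$ carries a regular non-K\"ahler BHE structure.

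The homotopy sequence shows that $N$ is simply connected, with $H_2(N,\Z)=\Z^{8-d}$. Its homology is therefore torsion-free. It is spin because $c_1$ pulls back to zero. A simply connected spin $6$-manifold with torsion-free homology and a free circle action is diffeomorphic to $j(S^2\times S^4)\,\sharp\,(j+1)(S^3\times S^3)$, where $j$ is its second Betti number \cite{GL}; compare \cite{GGP}.
\end{proof}

\subsection{Rational elliptic surfaces}
\begin{proof}[Proof of Theorem~\ref{thm:examples}(b)]
Now $c_1$ is the class of a fibre of the elliptic fibration, $c_1^2=0$, and we take $\beta=0$. The class $\Gamma=L-\ell_1$ is nef, with $\Gamma^2=0$ and $\Gamma\cdot c_1=2$. Let $\alpha=c_1+t\Gamma$, with $t$ rational and $0<t<\frac3{20}$. It is ample by Nakai's criterion, since all fibres are irreducible. We have $\alpha^2=4t$, $\bar s=1$ and $\gamma=\frac12(c_1-t\Gamma)$. The classes $\frac12\alpha\pm\gamma$ are nef and $\gamma^2/\alpha^2=-\frac14$, so $e(\gamma)\le0$.

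Let $D$ be an effective $\mathbb Q$-divisor in $\alpha$, let $p\in M$, and let $\Sigma_p$ be the fibre through $p$. Write $D=a\Sigma_p+D'$, with $\Sigma_p\not\subset{\rm supp}\,D'$. Intersecting with $\Gamma$ gives $a\le1$. Intersecting with $\Sigma_p$ gives ${\rm mult}_pD'\le2t$. The fibre has at worst a node or a cusp, so $\lct_p(\Sigma_p)\ge\frac56$. By H\"older's inequality,
\[
\frac1{\lct_p(D)}\le\frac a{\lct_p(\Sigma_p)}+{\rm mult}_pD'\le\frac65+2t<\frac32 .
\]
Thus $\lct(\alpha)>\frac23$ and $\delta=\delta(\alpha)>1$.

By \cite[Thm.~2.4 and Sec.~3.2]{Zhang}, $\cK$ is coercive and a cscK metric exists, provided that $\delta\alpha-c_1$ is ample and
\[
\delta>2\,\frac{c_1\cdot\alpha}{\alpha^2}-\sup\{x:\ c_1-x\alpha\text{ is ample}\}.
\]
Here the right side equals $1$, and $\delta\alpha-c_1=(\delta-1)c_1+\delta t\Gamma$ is ample. The cscK metric has positive scalar curvature, so Proposition~\ref{p:criterion} gives a solution of \eqref{PDE}.

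The resulting BHE $3$-fold is $S^1\times Y$, where $Y$ is the unit circle bundle of the canonical bundle of $M$. As $c_1$ is primitive, $Y$ is simply connected and spin, with $H_2(Y,\Z)=\Z^9$. Hence $Y=9(S^2\times S^3)$ by \cite{Smale}.
\end{proof}

\end{document}
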